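# Deviation results for Gaussian multiplicative chaos with weak noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M_\gamma$ be the total mass of a Gaussian multiplicative chaos with parameter $\gamma$, built from an arbitrary kernel and an arbitrary probability measure. Assume only that it has a moment of order greater than one for some $\gamma>0$. We show that $\log M_\gamma$ is close to $G(\gamma N)$, where $N$ is a standard normal variable and $G$ is a deterministic Moser–Trudinger profile. The error is explicit and depends on the model only through one second moment. Moderate, large and very large deviations as $\gamma\to0$ follow. We also prove that $\log\mathbb E M_\gamma^p$ obeys the mean-field formula up to $O(\log p)$ throughout the subcritical range. The critical order of moments is $\beta_*\gamma^{-2}+O(\log(1/\gamma))$, where $\beta_*$ is the best Moser–Trudinger exponent. Both logarithms are optimal. For the stochastic heat equation in dimension $d\ge3$, this proves the upper tail predicted by weak-noise theory and identifies a constant of Greven and den Hollander.

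**Keywords:** multiplicative cascades; Gaussian multiplicative chaos; large deviations; moment bounds; hypercontractivity; stochastic heat equation.

**MSC:** 60F10; 60G57; 60G15; 60H15.

## 1 Introduction

Mandelbrot's cascade [Man] attaches independent copies of a nonnegative weight $W$ of mean $1$ to the vertices of the $r$-ary tree. The average over paths of length $n$ of the product of the weights is a martingale. Its limit $Z_r^\infty$ is the total mass of the cascade. When $W$ is unbounded, a nondegenerate $Z_r^\infty$ has only finitely many moments [KP], so Laplace transforms give no access to its upper deviations. Liu and Rouault [LR] treated bounded weights in the limit $r\to\infty$. Klein, Lagnoux and Petit then proved the following.

**Theorem A** ([KLP]). *Suppose that $\log\mathbb P(W\ge w)\sim-cw$ with $0<c<\infty$. As $r\to\infty$, the mass $Z_r^\infty$ has Gaussian moderate deviations and satisfies a large deviation principle at speed $r$. For $\alpha>0$ and $0<\eta<ce$,*
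$$\log\mathbb P(Z_r^\infty\ge r^\alpha)\sim-ce\alpha\, r\log r,\qquad \log\mathbb E(Z_r^\infty)^{\eta r}=O(r).$$

The last estimate controls the moments all the way to the critical order, and it drives their proof. It comes from a recursion that is specific to trees. The same questions arise for continuous cascades and directed polymers. There no such recursion exists, and the critical order itself may be unknown. We answer these questions for all lognormal models at once, in the limit of weak noise.

Let $(\mathcal X,\mu)$ be a probability space and let $f_1,f_2,\dots$ be real measurable functions on $\mathcal X$. Let $g=(g_i)$ be independent standard normal variables, realized as the coordinates of $\Omega=\mathbb R^{\mathbb N}$. Put
$$M_\gamma^n=\int_{\mathcal X}\exp\Big(\sum_{i\le n}\big(\gamma g_if_i-\tfrac{\gamma^2}{2}f_i^2\big)\Big)\,d\mu,\qquad M_\gamma=\lim_{n\to\infty}M_\gamma^n .$$
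This is the general Gaussian multiplicative chaos [Kah, Sha], with kernel $\sum_if_i(x)f_i(y)$. Its *critical order* is
$$p_c(\gamma)=\sup\{p\ge1:\ \sup\nolimits_n\mathbb E(M_\gamma^n)^p<\infty\}.$$
Examples include lognormal cascades, log-correlated fields, and the stationary solution of the stochastic heat equation.

At fixed $\gamma$, power-law tails are known for log-correlated fields [Won] and for lattice polymers [JL]. At a fixed level and as $\gamma\to0$, large deviation principles for Wiener chaos expansions appear in [PT, QX]. Semiclassical limits in Liouville theory are studied in [LRV, FT].

The far upper tail requires more, namely moments of order $\gamma^{-2}$ up to the threshold where they become infinite. Integer moments are partition functions of attractive mean-field gases. Their limit is known up to the threshold for logarithmic kernels [CLMP, Kie]; see [DRG] for sharp bounds on the torus. Berman [Ber] treated general kernels under stronger integrability assumptions. He asked what happens when only the two-particle partition function is assumed finite at some temperature. The general mean-field bounds of [CD, Eld] involve the complexity of a set of gradients, which is infinite in all three examples above.

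For the stochastic heat equation in dimension $d\ge3$, Meerson, Sasorov and Vilenkin [MSV] predicted a weak-noise large deviation principle whose upper tail is governed by a soliton. See [GLT] for rigorous results in dimension one and [LeD] for dimension two. On $\mathbb Z^d$, Greven and den Hollander [GH] studied the threshold $b_m$ of $\gamma^2$ for finiteness of the $m$th moment. They proved that $(m-1)b_m$ converges, but their theorem does not identify the limit.

Our proofs rest on one idea. A deviation is produced by a shift of the Gaussian variables, and the difficulty is that the shift may depend on the noise. We write the weakly disordered chaos as an average of a strongly disordered one over an auxiliary Gaussian vector. The shift then changes only the density of that vector. The original noise becomes a small perturbation, which hypercontractivity controls from both sides.

Several ingredients come from earlier work. The passage from shifts to tails by isoperimetry is the method of Borell and Ledoux [Led]. Blurring a noise-dependent parameter at an entropy cost is the PAC-Bayesian device [Cat], and is related to Latała's covering argument [Lat]. The use of stochastic control for mean-field bounds follows Eldan [Eld].

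Section 2 states the results. Deviations are treated in Section 3, moments in Section 4, and examples in Section 5. The appendix collects the Gaussian inequalities that we use.

## 2 Main results

We assume that $p_c(\gamma)>1$ for some $\gamma>0$. By Nelson's inequality (A1), the martingale $(M_{\gamma_0}^n)_n$ is then bounded in $L^2$ for some $\gamma_0>0$. After multiplying the $f_i$ by $\gamma_0$, we have
$$L:=\log\sup_n\mathbb E(M_1^n)^2<\infty.\tag{H}$$
For $h\in\ell^2$, with norm $|h|$, put
$$S(h)=\int_{\mathcal X}\exp\Big(\sum_ih_if_i\Big)d\mu,\qquad \sigma^2=\sum_i\Big(\int f_i\,d\mu\Big)^2 .$$
For $R\ge0$ and $\beta>0$, define
$$G(R)=\max_{|h|\le R}\log S(h),\qquad G(-R)=\min_{|h|\le R}\log S(h),$$
$$I(x)=\inf\big\{\tfrac12|h|^2:\ S(h)=x\big\},\qquad \kappa(\beta)=\sup_h\Big[\log S(h)-\frac{|h|^2}{2\beta}\Big].$$
Let $\beta_*=\sup\{\beta:\kappa(\beta)<\infty\}$. For the planar free field, finiteness of $\kappa(\beta)$ is the Moser–Trudinger inequality.

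**Theorem 1** (Gaussian approximation). *Assume (H) and let $0<\gamma\le1/15$. On an enlarged probability space there is a standard normal variable $N$ such that, almost surely,*
$$\big|\log M_\gamma-G(\gamma N)\big|\le\gamma\,\big(4+4L+10\gamma^2N^2\big).$$

For the far tail we use the following regularity condition, which holds in the examples of Theorem 4:
$$\beta_*<\infty\quad\text{and}\quad G(R)/R^2\text{ converges as }R\to\infty.\tag{R}$$

**Theorem 2** (deviations). *Assume (H) and let $\gamma\to0$.*

1. Moderate deviations. *If $\sigma>0$ and $\gamma\ll a_\gamma\ll1$, then $(M_\gamma-1)/a_\gamma$ satisfies a large deviation principle at speed $a_\gamma^2/\gamma^2$ with rate function $x^2/(2\sigma^2)$.*
2. Large deviations. *$M_\gamma$ satisfies a large deviation principle at speed $\gamma^{-2}$ with good rate function $I$.*
3. Very large deviations. *Under (R), if $x_\gamma\to\infty$ at any rate, then*
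$$\log\mathbb P(M_\gamma\ge x_\gamma)\sim-\beta_*\gamma^{-2}\log x_\gamma.$$
4. All levels at once. *Under (R), if $\sigma>0$ and $(x_\gamma-1)/\gamma\to\infty$, then*
$$\log\mathbb P(M_\gamma\ge x_\gamma)\sim-\gamma^{-2}I(x_\gamma).$$

**Theorem 3** (moments). *Assume (H).*

1. *Let $0<\gamma\le1/15$, $p>1$, $\beta=p\gamma^2$ and $\delta=600(1+2\beta)^2\gamma^2\log(1/\gamma)$. Then*
$$\kappa(\beta-\gamma^2)\le\frac1p\log\mathbb EM_\gamma^p\le\kappa\Big(\frac{\beta}{1-\delta}\Big)+\delta L,$$
*where the upper bound requires $\delta\le1/2$.*
2. *If $p\gamma^2=\beta<\beta_*$ is fixed and $p\to\infty$, then $\log\mathbb EM_\gamma^p=p\,\kappa(\beta)+O(\log p)$.*
3. *If $\beta_*=\infty$, then $\gamma^2p_c(\gamma)\to\infty$. Otherwise, for some constant $C$ and all small $\gamma$,*
$$\frac{\beta_*}{\gamma^2}-C\log\frac1\gamma\le p_c(\gamma)\le\frac{\beta_*}{\gamma^2}+1 .$$
4. *The logarithms in items 2 and 3 cannot be replaced by functions of smaller order.*

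Theorem 2 and items 2–4 of Theorem 3 are invariant under rescaling of the $f_i$. They therefore apply to every chaos with $p_c\not\equiv1$, and we state the examples without the normalization (H).

**Theorem 4** (examples).

1. Cascades and log-correlated fields. *Condition (R) holds for the $r$-ary cascade with $W=e^{\gamma g_1-\gamma^2/2}$, and $\beta_*=2\log r$. It also holds, with $\beta_*=2d$, for normalized Lebesgue measure on a bounded open set $\mathcal X\subset\mathbb R^d$ and a covariance $-\log|x-y|+k(x,y)$ with $k$ continuous on $\overline{\mathcal X}^2$.*

2. Large branching number. *Let $W=e^{sg_1-s^2/2}$ with $s>0$ fixed, and let $\alpha>0$. As $r\to\infty$,*
$$\log\mathbb P(Z_r^\infty\ge r^\alpha)\sim-\frac{(\log r)^2}{2s^2}\,\min_{n\in\mathbb N,\ n\ge1}\frac{(n+\alpha)^2}{n}.$$

3. Stochastic heat equation. *Let $\mathbb G$ be $\mathbb Z^d$ or $\mathbb R^d$, with $d\ge3$. Let $\xi$ be space-time white noise. Let $\varphi\ge0$ be even, nonzero and compactly supported, and smooth if $\mathbb G=\mathbb R^d$. Consider the Itô equation*
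$$\partial_tU=\Delta U+\gamma\,U\,(\varphi*\xi),\qquad U(0,\cdot)=1 .$$
*For small $\gamma$, the limit in law of $U(t,0)$ as $t\to\infty$ is a chaos $M_\gamma$ with $p_c>1$ and $\sigma>0$. Condition (R) holds, and*
$$\beta_*=2\inf_{\psi\ne0}\frac{\|\nabla\psi\|_2^2\,\|\psi\|_2^2}{\|\varphi*\psi^2\|_2^2}.\tag{1}$$

On $\mathbb Z^d$, $\Delta$ denotes the generator of the rate-one simple random walk. In both cases $\|\nabla\psi\|_2^2=\langle\psi,-\Delta\psi\rangle$.

**Remarks.**

1. Theorems 2 and 4 prove the large deviation principle and the power-law upper tail predicted in [MSV], with the limits of weak noise and high level taken in any order. For $\mathbb G=\mathbb Z^d$ and $\varphi=\mathbf 1_{\{0\}}$, Theorem 3 gives
$$(m-1)b_m=2\inf_\psi\frac{\|\nabla\psi\|_2^2\|\psi\|_2^2}{\|\psi\|_4^4}+O\Big(\frac{\log m}{m}\Big).$$
Up to normalization, the limit in [GH] is therefore Weinstein's excitation threshold for the discrete nonlinear Schrödinger equation [Wei].

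2. For integer $p$ and $K_n=\sum_{i\le n}f_i\otimes f_i$,
$$\mathbb E(M_\gamma^n)^p=\int\exp\Big(\frac\beta p\sum_{i<j}K_n(x_i,x_j)\Big)d\mu^{\otimes p}.$$
By the Gibbs variational principle, $\kappa(\beta)$ is the mean-field free energy of this gas. Theorem 3 thus answers Berman's question at the level of the free energy for positive definite attractive kernels.

3. Theorem 1 and item 1 of Theorem 3 hold for every nonnegative $F\in L^2(\Omega)$ of mean one. In that setting $M_\gamma$ is replaced by the Ornstein–Uhlenbeck average $T_\gamma F$, $S(h)$ by $\mathbb EF(g+h)$, and $L$ by $\log\mathbb EF^2$. They form a dimension-free converse to Nelson's inequality: $\|T_\gamma F\|_p$ is determined, up to a small power of $\|F\|_2$, by the correlations of $F$ with exponentials.

4. Items 1 and 2 of Theorem 2 are within reach of the methods of [PT, QX]. Theorem A concerns non-lognormal weights and is not a special case of our results. We do not treat the far lower tail or the endpoint $\beta=\beta_*$.

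| Question | Earlier work | Here |
|---|---|---|
| Deviations at a fixed level | Chaos expansions [PT, QX] | Explicit error (Theorem 1) |
| All deviation regimes | Trees with exponential tails [KLP] | Any kernel satisfying (R) (Theorem 2) |
| High moments | Logarithmic kernels, or stronger integrability [CLMP, Kie, Ber] | Any kernel, error $O(\log p)$ (Theorem 3) |
| Critical order | Self-similar models [KP, Kah]; unidentified constant [GH] | Any kernel, error $O(\log(1/\gamma))$ (Theorem 3) |

*Table 1. Earlier results and the results of this paper.*

## 3 Deviations

Fix a Borel version $F:\Omega\to[0,\infty)$ of $M_1$. Then $\mathbb EF=1$ and $\mathbb EF^2=e^L$. For all $t\in[0,1]$ and $x\in\Omega$, put
$$u(t,x)=\mathbb EF(x+\sqrt{1-t}\,g),\qquad F_\gamma(x)=u(\gamma^2,\gamma x)=T_\gamma F(x).$$
Since $T_\gamma M_1^n=M_\gamma^n$ and $M_1^n\to F$ in $L^2$, we have $F_\gamma=M_\gamma$ almost surely. Write $e_h=e^{\langle h,g\rangle-|h|^2/2}$.

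### 3.1 About the function $G$

**Proposition 5.**

1. *$S(h)=\mathbb E[Fe_h]=u(0,h)$, and*
$$-\tfrac L2-\tfrac32|h|^2\le\log S(h)\le\tfrac L2+\tfrac12|h|^2.\tag{2}$$
2. *The function $\log S$ maps the closed ball of radius $R$ onto $[G(-R),G(R)]$. The function $G$ is continuous and nondecreasing, and $G(R)=\sigma R+O(R^2)$ as $R\to0$.*
3. *$G$ is convex on $[0,\infty)$. If $\mu(B)>0$ and $\mathcal E(B)=\sum_i\big(\mu(B)^{-1}\int_Bf_i\,d\mu\big)^2$, then for $R\ge0$*
$$G(R)\ge R\sqrt{\mathcal E(B)}+\log\mu(B).\tag{3}$$
*In particular $G(R)\ge\sigma R$.*
4. *$\limsup_{R\to\infty}G(R)/R^2=1/(2\beta_*)$, and $\kappa$ is locally Lipschitz on $(0,\beta_*)$.*

*Proof.* 1. The Cauchy–Schwarz inequality gives $\mathbb E[Fe_h]\le e^{L/2+|h|^2/2}$. It also gives
$$1\le\mathbb E[Fe_h]\,\mathbb E[F/e_h]\le\mathbb E[Fe_h]\,e^{L/2+3|h|^2/2}.$$
For finitely supported $h$, Gaussian integration gives $S(h)=\mathbb E[Fe_h]$. The upper bound, applied to $\pm h/|h|$, shows that $h\mapsto\sum h_if_i$ extends to a bounded map from $\ell^2$ to $L^2(\mu)$. Applied to $2h$, it gives the uniform integrability needed to extend the identity to all $h$. The equality with $u(0,h)$ is the Cameron–Martin formula.

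2. We have $\mathbb E[e_he_k]=e^{\langle h,k\rangle}$, and the $e_k$ are total in $L^2$. Hence $S$ is both weakly continuous and uniformly norm-continuous on balls. Balls are weakly compact and connected, which with (2) gives the first assertions. The expansion at $0$ follows from $\|e_h-1-\langle h,g\rangle\|_2=O(|h|^2)$ and $\mathbb E[Fg_i]=\int f_i\,d\mu$.

3. By Hölder's inequality $\log S$ is convex. Hence so is $G(R)=\sup_{|h|\le1}\log S(Rh)$. For (3), apply Jensen's inequality on $B$ and optimize over $h$.

4. We have $\kappa(\beta)=\sup_{R\ge0}[G(R)-R^2/(2\beta)]$. This gives the limit superior, and shows that $\kappa$ is a convex function of $1/\beta$. ∎

### 3.2 A law of large numbers uniform in the shift

**Proposition 6.** *Let $0<\gamma\le1/15$. There is a Borel function $\Xi:\Omega\to[1,\infty]$ with $\mathbb E\Xi\le3e^L$ such that, whenever $\Xi(g)<\infty$,*
$$\big|\log F_\gamma(g+h/\gamma)-\log S(h)\big|\le2\gamma\big(L+5|h|^2+\log\Xi(g)\big)\qquad\text{for all }h\in\ell^2 .$$

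*Proof.* Let $\nu$ be the law of $g/\sqrt2$. The density of its translate by $h$ is
$$\ell_h(y)=e^{2\langle h,y\rangle-|h|^2},\qquad\text{with}\quad \|\ell_h\|_{L^2(\nu)}=e^{|h|^2}.$$
Put $a(y)=u(\frac12,y)$ and $b(y,g)=u(\frac12+\gamma^2,y+\gamma g)$. The semigroup property of $u$ gives, for every $g$ and $h$,
$$S(h)=\int\ell_h\,a\,d\nu,\qquad F_\gamma(g+h/\gamma)=\int\ell_h\,b(\cdot,g)\,d\nu.\tag{4}$$
Both $a$ and $b$ have mean $1$. They are almost surely positive, by item 2 of Lemma A.1 with $m=-1/4$.

Let $q=1+1/(4\gamma)$ and define
$$\Xi_+(g)=\int a^2(b/a)^{2q}\,d\nu,\qquad \Xi_-(g)=\int a^2(b/a)^{2-2q}\,d\nu .$$
Put $\Xi=\max(1,\Xi_+,\Xi_-)$. Set $\Xi=\infty$ on the null set of $g$ for which $b(\cdot,g)$ is not $\nu$-almost everywhere positive and finite.

For fixed $y$, let $F^y(z)=F(y+z/\sqrt2)$. Then $a(y)=\mathbb EF^y$ and $b(y,\cdot)=T_\rho F^y$, with $\rho=\sqrt2\gamma$. Moreover $\rho(1+2q)=\sqrt2(\frac12+3\gamma)<1$. Item 2 of Lemma A.1, applied to $F^y/a(y)$, therefore gives
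$$\mathbb E\Xi_\pm\le\int\mathbb E(F^y)^2\,\nu(dy)=e^L .$$

Denote the two quantities in (4) by $A$ and $B$, in that order. Hölder's inequality, followed by Cauchy–Schwarz, gives
$$B\le A^{1-1/q}\Big(\int\ell_h\,a\,(b/a)^q\,d\nu\Big)^{1/q}\le A^{1-1/q}\big(e^{|h|^2}\Xi^{1/2}\big)^{1/q},$$
$$A\le B^{1-1/q}\Big(\int\ell_h\,a\,(b/a)^{1-q}\,d\nu\Big)^{1/q}\le B^{1-1/q}\big(e^{|h|^2}\Xi^{1/2}\big)^{1/q}.$$
With $Y=|h|^2+\frac12\log\Xi-\log A$, these inequalities read
$$-\frac{Y}{q-1}\le\log\frac BA\le\frac Yq.$$
Hence $Y\ge0$ and $|\log(B/A)|\le4\gamma Y$. The lower bound in (2) completes the proof. ∎

### 3.3 Proof of Theorem 1

Put $\varepsilon(R)=\gamma(4+4L+10R^2)$, and let $\Phi$ be the standard normal distribution function. By Markov's inequality, $\Omega_0=\{\Xi\le6e^L\}$ has probability at least $1/2$. Proposition 6 gives
$$\big|\log F_\gamma(g+h/\gamma)-\log S(h)\big|\le\varepsilon(|h|)\qquad(g\in\Omega_0,\ h\in\ell^2).$$

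Let $R\ge0$. On $\Omega_0+\{h/\gamma:|h|\le R\}$, the function $\log F_\gamma$ lies between $G(-R)-\varepsilon(R)$ and $G(R)+\varepsilon(R)$. By (A2), this set has inner probability at least $\Phi(R/\gamma)$.

Next, let $h$ attain $G(R)$, or $G(-R)$. On $\Omega_0+h/\gamma$, the function $\log F_\gamma$ is within $\varepsilon(R)$ of that value. By (A2), this set has probability at least $\Phi(-R/\gamma)$.

Together these bounds give, for every real $R$,
$$\begin{aligned}\mathbb P\big(\log M_\gamma\le G(R)+\varepsilon(R)\big)&\ge\Phi(R/\gamma),\\ \mathbb P\big(\log M_\gamma\ge G(R)-\varepsilon(R)\big)&\ge1-\Phi(R/\gamma).\end{aligned}\tag{5}$$
Let $Q$ be the quantile function of $\log M_\gamma$. Since $G$ and $\varepsilon$ are continuous, (5) gives $|Q(\Phi(R/\gamma))-G(R)|\le\varepsilon(R)$ for all $R$. It remains to choose $N$ so that $\log M_\gamma=Q(\Phi(N))$ almost surely. ∎

### 3.4 Proof of Theorem 2, items 1 and 2 (moderate and large deviations)

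Fix $A>0$. On $\{|\gamma N|\le Aa_\gamma\}$, Theorem 1 and Proposition 5 give
$$(M_\gamma-1)/a_\gamma=\sigma\gamma N/a_\gamma+O(a_\gamma+\gamma/a_\gamma).$$
The complementary event has probability at most $2\exp(-A^2a_\gamma^2/(2\gamma^2))$. As $A$ is arbitrary, $(M_\gamma-1)/a_\gamma$ is exponentially equivalent to $\sigma\gamma N/a_\gamma$. Item 1 follows from [DZ, Theorem 4.2.13].

In the same way, $M_\gamma$ is exponentially equivalent to $e^{G(\gamma N)}$ at speed $\gamma^{-2}$. The contraction principle gives the good rate function $\inf\{R^2/2:e^{G(R)}=x\}$. This equals $I(x)$ by item 2 of Proposition 5. ∎

### 3.5 Proof of Theorem 2, items 3 and 4 (very large deviations)

Under (R) we have $G(R)\sim R^2/(2\beta_*)$. Since $G$ is convex on $[0,\infty)$ and $G(0)=0$, each $x>1$ equals $e^{G(R)}$ for a unique $R>0$. Then $I(x)=R^2/2$.

Put $\theta=\varepsilon(R)/G(R)$ and suppose that $\theta\le1/4$. Convexity and the bound $\varepsilon(2R)\le4\varepsilon(R)$ give
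$$(G+\varepsilon)\big((1-2\theta)R\big)<G(R)\le(G-\varepsilon)\big((1+4\theta)R\big).$$
By (5),
$$1-\Phi\big((1+4\theta)R/\gamma\big)\le\mathbb P(M_\gamma\ge x)\le1-\Phi\big((1-2\theta)R/\gamma\big).$$
Hence $\log\mathbb P(M_\gamma\ge x)\sim-R^2/(2\gamma^2)$ whenever $\theta\to0$ and $R/\gamma\to\infty$.

In item 3 we have $R\to\infty$, so $\theta=O(\gamma)$ and $R^2/2\sim\beta_*\log x$. In item 4 we have $G(R)\ge c(R+R^2)$ for all $R\ge0$, so $\theta=O(\gamma+\gamma/R)$. Moreover $R/\gamma\to\infty$, because $G(R)=O(R)$ near $0$. ∎

## 4 Moments

### 4.1 Proof of Theorem 3, item 1 (lower bound)

We have $S(h)=\mathbb EF_\gamma(g+h/\gamma)=\mathbb E[F_\gamma e_{h/\gamma}]$. By Hölder's inequality,
$$S(h)\le\|F_\gamma\|_p\exp\Big(\frac{|h|^2}{2\gamma^2(p-1)}\Big).$$
Take logarithms and optimize over $h$. ∎

### 4.2 Proof of Theorem 3, item 1 (upper bound)

Put $t=\gamma^2$, $\Lambda=1+2\beta$, $\beta'=\beta/(1-\delta)$ and $\kappa'=\kappa(\beta')$. We may suppose that $\kappa'<\infty$.

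*Reduction.* We argue for a general nonnegative $F$ of mean one. Conditioning $F$ on $g_1,\dots,g_n$ increases neither $L$ nor $\kappa'$. Next replace $F$ by $(F\wedge m+1/m)/c_m$, where $c_m\to1$ restores the mean. This replaces $S$ by at most $(S+1/m)/c_m$, and changes $L$ by $o(1)$ as $m\to\infty$. By Fatou's lemma, we may therefore assume that $F$ is a function on $\mathbb R^n$ bounded above and away from zero.

Let $B$ be a standard Brownian motion in $\mathbb R^n$. Let $w$ be a progressively measurable square-integrable process, and put $h=\int_0^1w_s\,ds$. By (A3), it suffices to prove
$$\mathcal D:=\mathbb E\log u(t,\gamma B_1+h)-\frac1{2\beta}\mathbb E\int_0^1|w_s|^2ds-\kappa'\le\delta L .$$

*An auxiliary variable.* Keep $\nu$, $\ell_k$ and $a$ as in Section 3.2. For $s\in[0,1]$, put
$$b_s(y)=u(\tfrac12+ts,\;y+\gamma B_s),$$
so that $b_0=a$. Define $c_s(y)$ in the same way with $F^2$ in place of $F$, and let $D_s=\log(c_s/b_s^2)$. By (4),
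$$\pi_k=\frac{\ell_k\,a}{S(k)}\,\nu\quad(k\in\mathbb R^n),\qquad \Pi=\frac{\ell_h\,b_1}{u(t,\gamma B_1+h)}\,\nu$$
are probability measures. Given $B$, draw $y$ from $\Pi$. From now on $\mathbb E$ averages over both $B$ and $y$. Write $H$ for relative entropy, and put
$$\Gamma=\kappa'+\frac{|h|^2}{2\beta'}-\log S(h)\ge0,\qquad \mathcal A=\mathbb E\big[H(\Pi|\pi_h)+\Gamma\big].$$
We have
$$\frac{d\Pi}{d\pi_h}=\frac{b_1}{b_0}\,\frac{S(h)}{u(t,\gamma B_1+h)},\qquad\int_0^1|w_s|^2ds=|h|^2+\int_0^1|w_s-h|^2ds .$$
Therefore
$$\mathcal D=\mathbb E\log\frac{b_1(y)}{b_0(y)}-\mathcal A-\frac{\delta}{2\beta}\mathbb E|h|^2-\frac1{2\beta}\mathbb E\int_0^1|w_s-h|^2ds.\tag{6}$$
We show that the three negative terms absorb the first one, up to $\delta L$.

*Step 1: changing the reference measure.* For any $k$, we have $\ell_h^2/\ell_k=e^{2|h-k|^2}\ell_{2h-k}$. Together with the definition of $\kappa'$, this gives
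$$\log\int\frac{d\pi_h}{d\pi_k}\,d\pi_h=2|h-k|^2+\log\frac{S(k)S(2h-k)}{S(h)^2}\le\Big(2+\frac1{\beta'}\Big)|h-k|^2+2\Gamma .$$
Write $H(\Pi|\pi_k)=H(\Pi|\pi_h)+\int\log\frac{d\pi_h}{d\pi_k}\,d\Pi$, and apply (A4) to the last term with reference measure $\pi_h$. For any $k$ that is a function of $B$, we obtain
$$\mathbb EH(\Pi|\pi_k)\le2\mathcal A+\frac\Lambda\beta\,\mathbb E|h-k|^2.\tag{7}$$

*Step 2: the local second moments.* Let $\mathbb E_0$ denote expectation when $y$ has law $\nu$ and is independent of $B$. Then $\mathbb E_0c_s=e^L$. As in Section 3.2, item 2 of Lemma A.1, with $m=-2$ and $\rho=\gamma\sqrt{2s}$, gives $\mathbb E_0[a^4b_s^{-2}]\le e^L$. By Hölder's inequality,
$$\mathbb E_0\big[a\,e^{D_s/4}\big]=\mathbb E_0\big[(a^4b_s^{-2})^{1/4}c_s^{1/4}\big]\le e^{L/2}.$$
Since $\pi_0=a\nu$, (A4) and (7) yield
$$\mathbb ED_s(y)\le2L+4\,\mathbb EH(\Pi|\pi_0)\le2L+8\mathcal A+\frac{4\Lambda}{\beta}\mathbb E|h|^2.\tag{8}$$

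*Step 3: removing the noise on dyadic intervals.* Let $J=\lceil\log_2(1/t)\rceil$, so that $J\le4\log(1/\gamma)$. Put $s_0=0$, and for $1\le j\le J$ put $s_j=2^{j-J}$ and $\lambda_j=s_j-s_{j-1}$. Then $\lambda_1\le2t$, $\lambda_j\le2\lambda_{j-1}$ for $j\ge2$, and $\sum_j\lambda_j=1$.

Let $k_1=0$. For $j\ge2$, let $k_j$ be the average of $w$ over $[s_{j-2},s_{j-1}]$. Thus $k_j$ is determined by $B$ up to time $s_{j-1}$. Jensen's inequality gives
$$\sum_j\lambda_j|h-k_j|^2\le2t|h|^2+2\int_0^1|w_s-h|^2ds.\tag{9}$$

Fix $j$, and consider the reference law under which $B$ is Brownian and, given $B$, the variable $y$ has law $\pi_{k_j}$. Under this law, $B_{s_j}-B_{s_{j-1}}$ is independent of $y$ and of $B$ up to time $s_{j-1}$.

Conditionally on these variables, the ratio $b_{s_j}(y)/b_{s_{j-1}}(y)$ is $T_\rho f$ evaluated at the normalized increment. Here
$$f(z)=\frac{F\big(y+\gamma B_{s_{j-1}}+\sqrt{1/2-ts_{j-1}}\;z\big)}{b_{s_{j-1}}(y)},\qquad\rho^2=\frac{t\lambda_j}{1/2-ts_{j-1}}\le4t\lambda_j .$$
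The function $f$ has mean $1$ and second moment $\exp D_{s_{j-1}}(y)$.

Take $q_j=4\Lambda/\lambda_j$, so that $\rho^2q_j\le16\Lambda t\le1$. By item 1 of Lemma A.1, the variable
$$\exp\Big\{q_j\Big(\log\frac{b_{s_j}(y)}{b_{s_{j-1}}(y)}-16\Lambda t\,D_{s_{j-1}}(y)\Big)\Big\}$$
has expectation at most $1$ under the reference law. The true law of $(B,y)$ has relative entropy $\mathbb EH(\Pi|\pi_{k_j})$ with respect to the reference law. So (A4) gives
$$\mathbb E\log\frac{b_{s_j}(y)}{b_{s_{j-1}}(y)}\le\frac{\lambda_j}{4\Lambda}\,\mathbb EH(\Pi|\pi_{k_j})+16\Lambda t\;\mathbb ED_{s_{j-1}}(y).$$

Sum over $j$ and use (7), (8) and (9). With $\eta=16\Lambda tJ$, we get
$$\mathbb E\log\frac{b_1(y)}{b_0(y)}\le2\eta L+\Big(\frac1{2\Lambda}+8\eta\Big)\mathcal A+\frac{t+8\eta\Lambda}{2\beta}\,\mathbb E|h|^2+\frac1{2\beta}\mathbb E\int_0^1|w_s-h|^2ds .$$
Finally,
$$8\eta\le t+8\eta\Lambda\le129\Lambda^2tJ\le\delta\le\tfrac12 .$$
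Substitution in (6) gives $\mathcal D\le\delta L$. ∎

### 4.3 Proof of Theorem 3, items 2 and 3 (critical order)

Item 2 follows from item 1, because $\kappa$ is locally Lipschitz on $(0,\beta_*)$ and $p\delta=O(\log p)$.

For $\gamma\le1$ we have $M_\gamma^n=\mathbb E[M_\gamma\mid g_1,\dots,g_n]$. Hence $p_c(\gamma)=\sup\{p:\mathbb EM_\gamma^p<\infty\}$. By item 1, this moment is infinite if $(p-1)\gamma^2>\beta_*$. It is finite if $\delta\le1/2$ and $p\gamma^2<(1-\delta)\beta_*$. This proves item 3. ∎

### 4.4 Proof of Theorem 3, item 4 (optimality)

Under $\mu$, let $x_1,x_2,\dots$ be independent uniform angles. Let $\tau$ be independent of them, with $\mu(\tau\ge n)=2^{-n}$ for $n\ge0$. Take the functions $\mathbf 1_{\tau\ge n}\cos x_n$ and $\mathbf 1_{\tau\ge n}\sin x_n$ for $n\ge1$. Put $j(s)=\frac1{2\pi}\int_0^{2\pi}e^{s\cos x}dx$. Then
$$M_\gamma=\sum_{n\ge0}2^{-n-1}W_1\cdots W_n,\qquad S(h)=\sum_{n\ge0}2^{-n-1}\prod_{i\le n}j(|h_i|),$$
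where $h_i\in\mathbb R^2$. The $W_i$ are independent copies of $W=e^{-\gamma^2/2}j(\gamma|Y|)$, with $Y$ standard normal in $\mathbb R^2$. For small $\gamma$ we have $\|W\|_2<2$, so $p_c(\gamma)\ge2$.

Let $k(\beta)=\max_{s\ge0}[\log j(s)-s^2/(2\beta)]$. This function is locally Lipschitz, vanishes for small $\beta$, is increasing where it is positive, and tends to infinity. The formula for $S$ shows that $\kappa(\beta)$ is finite if $k(\beta)<\log2$, and infinite if $k(\beta)>\log2$. Thus $k(\beta_*)=\log2$.

For $\beta=p\gamma^2$ near $\beta_*$, the maximizers in $k(\beta)$ stay in a compact subset of $(0,\infty)$. Integrating over an interval of length $p^{-1/2}$ around one of them gives
$$\mathbb EW^p=\frac{e^{-\beta/2}}{\gamma^2}\int_0^\infty e^{p(\log j(s)-s^2/(2\beta))}s\,ds\ge c\sqrt p\;e^{pk(\beta)}.$$
The variable $W$ is itself a chaos, and its function $\kappa$ is $k$. This proves optimality in item 2.

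For a small constant $c'>0$ and $p=\beta_*\gamma^{-2}-c'\log(1/\gamma)$, the same bound gives $\mathbb EW^p>2^p$ when $\gamma$ is small. Since $\mathbb EM_\gamma^p\ge2^{-p}(2^{-p}\mathbb EW^p)^n$ for every $n$, we get $p_c(\gamma)\le p$. ∎

## 5 Examples

### 5.1 Proof of Theorem 4, item 1 (cascades and log-correlated fields)

For the cascade, $\mu$ is uniform on $\{1,\dots,r\}^{\mathbb N}$, and the $f_i$ are the indicators of the cylinders of positive depth. For a log-correlated field, the $f_i$ come from the spectral decomposition of the covariance.

For small $\gamma$, the critical orders are $2\gamma^{-2}\log r$ [KP] and $2d\gamma^{-2}$ [Kah; BP, Chapter 3], respectively. Theorem 3 then gives the values of $\beta_*$.

A cylinder $B$ of depth $n$ has $\mathcal E(B)\ge n$ and $\mu(B)=r^{-n}$. A small ball $B\subset\mathcal X$ of radius $e^{-n}$ has $\mathcal E(B)\ge n-C$ and $\mu(B)\ge ce^{-dn}$. In both cases, optimizing (3) over $n$ gives $\liminf G(R)/R^2\ge1/(2\beta_*)$. With item 4 of Proposition 5, this proves (R). ∎

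### 5.2 Proof of Theorem 4, item 2 (large branching number)

Put $\lambda=\log r$ and $\tau=\sqrt{\lambda/2}$, and multiply the indicators of cylinders by $\tau$. Then $e^L=1+r^{-1/2}$, and $Z_r^\infty=M_\gamma$ with $\gamma=s/\tau$. For fixed $\rho>0$ and $R=\rho\lambda/\tau$, we claim that
$$G(R)=\lambda\max_{n\ge0}(\rho\sqrt n-n)+O(1).$$

The lower bound is (3). For the upper bound we may take $h\ge0$. Put $V=\tau h$, so that $|V|\le\rho\lambda$. Call a vertex $v$ large if $V_v>\lambda/4$; there are at most $16\rho^2$ large vertices.

At the other vertices, $e^{V_v}-1\le r^{1/4}V_v$. Along a uniform ray from any vertex, the expected sum of these terms is at most $r^{1/4}\rho\lambda\sum_{n\ge1}r^{-n/2}$. This is at most $1/2$ for large $r$. Expanding the product shows that the expected product of their weights $e^{V_v}$ is at most $2$.

Now classify the rays by their last large vertex, or by the root if they have none. This gives
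$$S(h)\le2(1+16\rho^2)\max_{n\ge0}r^{\rho\sqrt n-n},$$
which proves the claim.

Here $\varepsilon(R)=O(\sqrt\lambda)$ and $R/\gamma=\rho\lambda/s$. The result follows by applying (5) with $\rho$ on either side of $\min_{n\ge1}(n+\alpha)/\sqrt n$. ∎

### 5.3 Proof of Theorem 4, item 3 (stochastic heat equation)

Let $\mu$ be the law of the process $\omega$ with generator $\Delta$ started at $0$, and let $p_t$ be the density of $\omega_t$. By the Feynman–Kac formula and time reversal, $U(t,0)$ has the law of the martingale
$$Z_t=\int\exp\Big(\gamma\int_0^t(\varphi*\xi)(ds,\omega_s)-\tfrac12\gamma^2t\|\varphi\|_2^2\Big)\mu(d\omega).$$
Its second moment is at most
$$\iint\exp\Big(\gamma^2\int_0^\infty(\varphi*\varphi)(\omega_s-\omega'_s)\,ds\Big)\mu(d\omega)\mu(d\omega').$$
This is finite for small $\gamma$, by transience and Khas'minskii's lemma.

Expand $\xi$ in an orthonormal basis $(\phi_i)$ of $L^2(\mathbb R_+\times\mathbb G)$ made of bounded, compactly supported functions. Put $f_i(\omega)=\int(\varphi*\phi_i)(s,\omega_s)\,ds$. Then $\mathbb E[Z_\infty\mid g_1,\dots,g_n]=M_\gamma^n$, so $Z_\infty=M_\gamma$. Identifying $\ell^2$ with $L^2(\mathbb R_+\times\mathbb G)$, we have
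$$S(h)=\int\exp\Big(\int_0^\infty(\varphi*h)(s,\omega_s)\,ds\Big)\mu(d\omega).$$
Since $\varphi\ge0$ is nonzero, $\sigma>0$. Let $\beta_0$ be the right-hand side of (1). It remains to prove that $G(R)/R^2\to1/(2\beta_0)$.

*Lower bound.* The infimum in (1) may be restricted to smooth, compactly supported $\psi\ge0$ with $\|\psi\|_2=1$. For such a $\psi$, put $m=\|\varphi*\psi^2\|_2^2$ and $\lambda=2\|\nabla\psi\|_2^2/m$. Take $h(s,\cdot)=\lambda\,\varphi*\psi^2$ for $s\in[1,1+\tau]$, and $h=0$ at other times. Let $V=\lambda\,\varphi*\varphi*\psi^2$.

Both $p_1$ and the constant $1$ dominate a positive multiple of $\psi$. Jensen's inequality for the spectral measure of $\psi$ therefore gives
$$S(h)\ge c\,\langle\psi,e^{\tau(\Delta+V)}\psi\rangle\ge c\,e^{\tau(\lambda m-\|\nabla\psi\|_2^2)}=c\exp\Big(\frac{m\,|h|^2}{4\|\nabla\psi\|_2^2}\Big),$$
where $c>0$ does not depend on $\tau$. Hence $\liminf G(R)/R^2\ge1/(2\beta_0)$. In particular $\beta_0>0$, by (2) applied to the rescaled field.

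*Upper bound.* By monotonicity and continuity of $S$, we may take $h\ge0$ smooth and compactly supported. Write $h_t=h(t,\cdot)$ and $V=\varphi*h$. Let $z$ solve $\partial_tz=\Delta z+Vz$ with $z(0)=\delta_0$. Then $S(h)=\lim_{t\to\infty}\|z(t)\|_1$ and $z(1)\le e^{\|\varphi\|_2|h|}p_1$.

Fix $\eta\in(0,1)$. By the definition of $\beta_0$,
$$\int Vz^2\le\|h_t\|_2\sqrt{2/\beta_0}\;\|\nabla z\|_2\|z\|_2\le(1-\eta)\|\nabla z\|_2^2+\frac{\|h_t\|_2^2}{2(1-\eta)\beta_0}\|z\|_2^2 .$$
For $t\ge1$, put
$$v(t)=z(t)\exp\Big(-\|\varphi\|_2|h|-\int_1^t\frac{\|h_s\|_2^2}{2(1-\eta)\beta_0}ds\Big).$$
Let $y(t)=\|v(t)\|_2^2$ and $m=\sup_{t\ge1}\|v(t)\|_1<\infty$. Nash's inequality $\|v\|_2^{2+4/d}\le C\|\nabla v\|_2^2\|v\|_1^{4/d}$ gives
$$y'\le-2\eta\|\nabla v\|_2^2\le-c\,\eta\,m^{-4/d}y^{1+2/d}.$$
Since $d>2$ and $y(1)\le\|p_1\|_2^2$, it follows that $\int_1^\infty y\,dt\le C_\eta m^{4/d}$.

We also have $\|v(1)\|_1\le1$ and $\frac d{dt}\|v\|_1\le\|\varphi\|_1\|h_t\|_2\sqrt y$. Therefore $m\le1+C_\eta|h|\,m^{2/d}$, and so $m\le C_\eta(1+|h|)^{d/(d-2)}$. We conclude that
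$$\log S(h)\le\frac{|h|^2}{2(1-\eta)\beta_0}+C_\eta(1+|h|).$$
Letting $\eta\to0$ gives $\limsup G(R)/R^2\le1/(2\beta_0)$. ∎

## A Gaussian inequalities

For $f\ge0$ on $\Omega$, let $T_\rho f(x)=\mathbb Ef(\rho x+\sqrt{1-\rho^2}\,g)$. For $m\ne0$, let $\|f\|_m=(\mathbb Ef^m)^{1/m}$. We use four standard facts.

**(A1)** *Hypercontractivity* [Nel, Bor]. Put $m'=1+\rho^2(m-1)$. If $m\ge1$, then $\|T_\rho f\|_m\le\|f\|_{m'}$. If $m<0<m'$, then $\|T_\rho f\|_m\ge\|f\|_{m'}$.

**(A2)** *Isoperimetry and shifts* (see [Led]). Let $\mathbb P(A)\ge1/2$. Then $A+\{h\in\ell^2:|h|\le a\}$ has inner probability at least $\Phi(a)$. Moreover $\mathbb P(A+h)\ge\Phi(-|h|)$ for every $h\in\ell^2$.

**(A3)** *The Boué–Dupuis formula* [BD]. For bounded measurable $\Psi$ on $\mathbb R^n$,
$$\log\mathbb Ee^{\Psi(B_1)}=\sup_v\mathbb E\Big[\Psi\Big(B_1+\int_0^1v_s\,ds\Big)-\frac12\int_0^1|v_s|^2ds\Big].$$
The supremum is over square-integrable processes that are progressively measurable for the Brownian filtration. In Section 4.2 we take $\Psi=p\log F_\gamma$ and $w=\gamma v$.

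**(A4)** *The entropy inequality.* For probability measures $\pi$ and $\pi'$,
$$\int\Psi\,d\pi\le H(\pi|\pi')+\log\int e^\Psi d\pi'.$$

**Lemma A.1.** *Let $f\ge0$ with $\mathbb Ef=1$, and put $D=\log\mathbb Ef^2$.*

1. *If $m\ge1$ and $\rho^2m\le1$, then $\log\mathbb E(T_\rho f)^m\le\rho^2m^2D$.*
2. *If $m\notin[0,1)$ and $\rho(1+|m|)\le1$, then $\log\mathbb E(T_\rho f)^m\le D$.*

*Proof.* The function $s\mapsto\log\mathbb Ef^s$ is convex and vanishes at $1$. It is therefore at most $(s-1)D$ on $[1,2]$, and at least $(s-1)D$ on $(0,1]$.

Under the hypotheses, $m'\in[1,2]$ when $m\ge1$, and $|m|/(1+|m|)\le m'\le1$ when $m<0$. In both cases (A1) gives
$$\log\mathbb E(T_\rho f)^m\le\frac m{m'}\log\mathbb Ef^{m'}\le\frac{\rho^2m(m-1)}{m'}\,D .$$
This proves item 1, and item 2 for $m\ge1$. For $m<0$, we have $\rho^2m(m-1)\le|m|/(1+|m|)\le m'$, which proves the remaining case. ∎
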